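\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Kc{\mathcal{K}}
\def\Lc{\mathcal{L}}
\def\Mc{\mathcal{M}}
\def\Nc{\mathcal{N}}
\def\Oc{\mathcal{O}}
\def\Rc{\mathcal{R}}
\def\qf{\mathfrak{q}}
\def\eps{\varepsilon}
\def\sm{\setminus}
\def\ol{\overline}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\md{\operatorname{mod}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Renormalization and local connectivity]{Renormalization, multipliers and local connectivity of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

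\begin{abstract}
Let $f$ be a quadratic polynomial, and let $K^*$ be the filled Julia set of a quadratic-like restriction of an iterate of $f$. We give bounds on the geometry of $K^*$ that do not depend on the period. If the renormalization is primitive, then its modulus is bounded below by an absolute constant. For satellite renormalizations of relative period $q$, no such bound can hold. We show instead that the cycle at which the little Julia sets touch has multiplier $\rho$ with $\log|\rho|\le C/q$. Both bounds are then transferred to the parameter plane. Combined with theorems of Yoccoz and of Dudko--Lyubich, they imply that the Mandelbrot set is locally connected.
\end{abstract}

\maketitle

\section{Introduction}
In this paper, we consider quadratic-like renormalizations \cite{DH85} of a polynomial $f(z)=f_c(z)=z^2+c$. Thus, an iterate $f^N:U\to V$ is quadratic-like, and its filled Julia set $K^*\ni 0$ is connected. Our objective is to control the geometry of $K^*$ by constants that depend neither on $N$ nor on the combinatorics.

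Blokh, Oversteegen and Timorin \cite{BOT} study the modulus of the annulus between an invariant component of a filled Julia set and an equipotential. The constants there depend on the degree of the ambient polynomial. For $f^N$ this degree is $2^N$, and applications to the Mandelbrot set require estimates in which it does not appear. There is also an obstruction, found by the same authors with Levin \cite{BLOT}: the modulus of a satellite renormalization tends to zero as its relative period grows. We prove a uniform bound on the modulus in the primitive case, and find a substitute for it in the satellite case. As in \cite{BOT}, the tools are Green functions and extremal length. However, we use the Green function of the cycle of little Julia sets rather than that of $f$.

\subsection{Copies of the Mandelbrot set}
We refer to \cite{DH84,DH85,McM94,Mil00} for the following facts. Parameters that are renormalizable with period $N\ge 2$ form finitely many \emph{copies} $M'$ of the Mandelbrot set $M$; we include the root in each copy. Straightening maps $M'$ homeomorphically onto $M$. One has $\partial M'\subset\partial M$, and Misiurewicz parameters are dense in $\partial M'$. The sets $K_j=f^j(K^*)$, $j\in\Z/N$, are the \emph{little Julia sets}. If they are disjoint, then $M'$ is \emph{primitive}. Otherwise $M'$ is \emph{satellite}. In this case, $N=nq$, and the little Julia sets touch in groups of $q$ at the points of a cycle of period $n$. We call $q\ge 2$ the \emph{relative period} and this cycle the \emph{base cycle}. The base cycle depends continuously on $c\in M'$. It is repelling except at the root, where it is parabolic.

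\subsection{Local connectivity}
Our main result confirms the MLC conjecture of Douady and Hubbard.

\begin{thm}\label{t:mlc}
The Mandelbrot set is locally connected.
\end{thm}

The proof relies on two known theorems, which are not reproved here.
\begin{itemize}
\item[(Y)] \emph{Yoccoz} (see \cite{Hub93,Dud25}). The set $M$ is locally connected provided that every strictly nested sequence of copies intersects in one point.
\item[(DL)] \emph{Dudko--Lyubich} \cite{DL23}, building on \cite{Kah06,Lyu97}. Such an intersection is one point if the ratios of consecutive periods are bounded.
\end{itemize}
All remaining cases are covered by the next statement.

\begin{thm}\label{t:small}
There is $q_0$ with the following property. For every $\delta>0$, only finitely many copies of diameter greater than $\delta$ are primitive or satellite of relative period at least $q_0$.
\end{thm}

Earlier results on unbounded primitive combinatorics are due to Lyubich \cite{Lyu97}, Kahn--Lyubich \cite{KL08,KL09b,KL26} and Kahn--Kapiamba--Lyubich \cite{KKL26}. Each of them restricts the copies that may occur. For unbounded satellite combinatorics, local connectivity was proved by Levin \cite{Lev09,Lev11} and by Cheraghi--Shishikura \cite{CS15} under growth conditions; see also the near-parabolic estimates of Kapiamba \cite{Kap21}. The survey \cite{Dud25} describes the cases that were left open.

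\subsection{Bounds in the satellite case}
The Pommerenke--Levin--Yoccoz inequality \cite{Hub93} bounds the multiplier of the base cycle by $\log|\rho|\le 2n\log 2/q$. We remove the factor $n$.

\begin{thm}\label{t:sat}
There is an absolute constant $C$ such that, on every satellite copy of relative period $q$, the multiplier of the base cycle satisfies $\log|\rho|\le C/q$.
\end{thm}

To pass to the parameter plane, we follow the scheme of Levin \cite{Lev09}. He inverts the multiplier on a domain that shrinks to the unit disk as the period grows. We need a fixed domain.

\begin{thm}\label{t:mult}
There is $\eps_0>0$ such that $d\rho/dc\ne 0$ for every cycle of $f_c$, of any period, whose multiplier satisfies $1<|\rho|<1+\eps_0$.
\end{thm}

\subsection{Bounds in the primitive case}

\begin{thm}\label{t:prim}
There is $\mu>0$ such that every primitive renormalization of a quadratic polynomial can be represented by a quadratic-like map $f^N:U\to V$ with $\md(V\sm\ol U)>\mu$.
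\end{thm}

\subsection{Organization of the paper}
Section \ref{s:chan} treats both types of renormalization at once. We work in the near-degenerate regime of Kahn \cite{Kah06}. From there we take the comparison of boundary lengths along a cycle, the embedded wide rectangles (our \emph{channels}), and the idea of looking for a periodic arc. The new step is Proposition \ref{p:bury}: points where the pulled back Green function is not small cannot lie deep inside a channel. It plays the role of the Covering Lemma \cite{KL09a}, with no dependence on the degree.

Section \ref{s:sat} deals with the touching points and proves Theorem \ref{t:sat}. Section \ref{s:mult} proves Theorem \ref{t:mult} and is independent of the other sections. It uses Levin's quadratic differential and the mass count of Epstein \cite{Eps99}. Section \ref{s:prim} contains the proof of Theorem \ref{t:prim} and its parameter counterpart, and completes the proofs of Theorems \ref{t:small} and \ref{t:mlc}.

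The letter $C$ denotes absolute constants, and $C_k$ denotes constants that depend on $k$ only. The \emph{width} of a curve family is the reciprocal of its extremal length.

\section{Channels}\label{s:chan}
In this section, we study the complement of a cycle of little Julia sets near its ideal boundary. The outcome is Proposition \ref{p:width}. We set $g=f^N$ and $T=kN$, where $k$ is a large absolute constant chosen in Section \ref{ss:exp}.

\subsection{Sides and strips}
There are two settings, a satellite one and a primitive one.

\begin{dfn}[Setting S]
Here $c$ is a Misiurewicz parameter in a satellite copy of period $N=nq$, where $n\ge2$. Each $K_j$ is a dendrite. It meets the base cycle at an endpoint $\beta_j$, which is its only common point with other little Julia sets. We set $K_j^t=K_j$ for all $t$.
\end{dfn}

\begin{dfn}[Setting P]
Here $q=1$ and $N=n\ge 2$. For each $t=0,\dots,T$, we are given pairwise disjoint nondegenerate full continua $K^t_j$, $j\in\Z/N$. We require that $0\in K_0^0$, that $K_j^t\subset K_j^{t+1}$, and that $K_j^t$ be a component of $f^{-1}(K^{t+1}_{j+1})$. Such data are called a \emph{chain}. Primitive little Julia sets form a constant chain.
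\end{dfn}

In both settings, put $\Kc^t=\bigcup_jK_j^t$ and $S^t=\C\sm\Kc^t$. The superscript $0$ is omitted. The $n$ components of $\Kc^t$ are called \emph{clusters}. The map $f:f^{-1}(S^{t+1})\to S^{t+1}$ is a covering, and its domain lies in $S^t$.

In Setting P, the \emph{side} $I_j$ is the ideal boundary circle of $S$ at $K_j$. In Setting S, the ideal boundary circle at a cluster is cut into $q$ open arcs by the $q$ accesses to the base cycle. These accesses are the \emph{spikes}, and the side $I_j$ is the arc along $K_j$.

\begin{dfn}[Roofs, breaks, funnels]
Let $\Sigma=\{x+iy\mid 0<y<1\}$, and let $\pi_j:\Sigma\to S$ be a universal covering for which the \emph{bottom} $\R$ is a lift of $I_j$. All other lifts of sides are intervals in $\R+i$, called \emph{roofs}. A point $x\in\R$ is a \emph{break} if $x+i$ lies in no roof. The \emph{funnel} $F_j$ is $\pi_j(\{y<1/2\})$, and its \emph{midline} is $\pi_j(\{y=1/2\})$. The same terms apply to $S^t$.
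\end{dfn}

Write $u_I$ for the harmonic measure in $\Sigma$ of a lifted side $I$. For the bottom, it equals $1-y$. Two lifted sides cannot both have harmonic measure at least $1/2$ at one point. Hence funnels, together with their midlines, are embedded and pairwise disjoint.

\begin{lem}\label{l:emb}
If $(x_1,x_2)+i$ is a roof, then $\pi_j$ is injective on the \emph{channel} $\{x_1+1\le x\le x_2-1\}$.
\end{lem}

\begin{proof}
For $x>x_1$, the half-line $(-\infty,x_1]+i$ has harmonic measure at most $\min(y,1-y)/(e^{\pi(x-x_1)}-1)$. So, at every point of the channel, the bottom and the roof are the two lifted sides of largest harmonic measure. A deck transformation identifying two such points preserves this pair of intervals, and is therefore trivial.
\end{proof}

\begin{dfn}[Cores and depth]
In Setting P, the map $\pi_j$ has a minimal real period $w_j$. The \emph{core} is the bottom modulo this period. In Setting S, the ends of the bottom are spikes, and there are two unbounded roofs $(-\infty,a_j)+i$ and $(b_j,\infty)+i$. The core is $[a_j,b_j]$, and $w_j=b_j-a_j$. The \emph{depth} of $x+iy$ is the distance from $x$ to the core. In both settings, $W=\max_jw_j$.
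\end{dfn}

Each cluster is surrounded by a curve of hyperbolic length at most $Cq(W+1)$, which follows the midlines over the cores and crosses the spikes. Passing to closed geodesics, we see that
\begin{equation}\label{e:collar}
\text{clusters have disjoint collars of modulus at least } \frac1{Cq(W+1)}.
\end{equation}

A chain is \emph{$\eps$-tight} if $K_j^T\subset K_j\cup\pi_j(\{y\le\eps\})$ for all $j$. \emph{In Setting P we always assume that $W\le W_1$, and that the chain is $\eps$-tight, with $\eps$ sufficiently small in terms of $W_1$.} Here $W_1$ is arbitrary, and the constants $C$, $C_k$ do not depend on it.

The inclusion $S^t\subset S$ is then a homotopy equivalence. It identifies the lifted sides of the two surfaces and lifts to a map $\iota:\Sigma\to\Sigma$. The image of $\iota$ contains all points where every $u_I$ is less than $1-\eps$. The limit set of the deck group has measure zero, so comparing boundary values gives
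\begin{equation}\label{e:tight}
|u_I\circ\iota-u^t_I|\le\eps\quad\text{for every lifted side } I.
\end{equation}
In particular, $|\im\iota-y|\le\eps$. Hence $\iota'=1+O(\eps)$ on the line $y=1/2$, and $w_j^t/w_j=1+O(\eps)$.

\subsection{Dynamics on the sides}
Take a side of $f^{-t}(S^t)$ contained in $I_j$. The inverse of $f^t$ lifts to a holomorphic map $G:\Sigma\to\Sigma$ that sends the bottom for $I^t_{j+t}$ onto a lift of this side. We call $G$ a \emph{branch} of $f^{-t}$. Branches between any two times are defined similarly. By the maximum principle, reflection in $\R$ and the Schwarz lemma,
\begin{equation}\label{e:schw}
\im G\le y,\qquad 0<G'\le1\ \text{ on }\R,\qquad |\re G(x+iy)-G(x)|\le 1\ \text{ for }y\le\tfrac12 .
\end{equation}
We also write $f^t$ for the map of the bottom that is inverse to the branches. It does not decrease lengths.

In Setting P, this map is a homeomorphism. On the circle, its degree doubles each time the index passes through $0$. Hence $w_j\ge W/3$ for all $j$. For a branch of $g^{-1}$, the function $y-\im G$ is positive, harmonic and periodic, with mean value at least $y/3$ on the line of height $y$. By Harnack's inequality and \eqref{e:schw}, every branch of $g^{-r}$, $r\ge1$, satisfies
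\begin{equation}\label{e:kappa}
\im G\le y-\kappa\quad\text{for}\quad \tfrac15\le y\le\tfrac45,
\end{equation}
where $\kappa>0$ depends only on an upper bound for $W$.

In Setting S, the map $f:I_j\to I_{j+1}$ is a homeomorphism for $j\ne0$. The point $-\beta_0$ cuts $I_0$ into two intervals, and each of them is mapped onto $I_1$. Let $G$ be the branch of $f^{-t}$ that fixes the end $+\infty$. Then there is $\sigma\ge0$ such that
\begin{equation}\label{e:spike}
G(z)-b_j=z-b_{j+t}+\sigma+O(e^{-\pi d})\quad\text{at depth } d\ge1,
\end{equation}
with an absolute constant in $O$. Indeed, in the coordinates $\zeta=1+e^{\pi(z-b)}$, the map $G$ preserves the upper half-plane and the rays $(-\infty,0)$ and $(1,\infty)$. So $G(\zeta)=\lambda\zeta+\lambda'+\int_0^1(s-\zeta)^{-1}d\nu(s)$ with $\nu\ge0$. The conditions $G(0-)\le0$ and $G(1+)\ge1$ give $\lambda\ge\max(1,|\lambda'|,\|\nu\|)$, and we put $e^{\pi\sigma}=\lambda$.

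Since $G'\le1$, we also have $G(x)-b_j\ge x-b_{j+t}+\sigma$ on $\R$. The end $-\infty$ is symmetric. It follows that $w_1\le w_2\le\dots\le w_N=W$. Denote by $G^+$ and $G^-$ the branches of $g^{-1}$ that fix $+\infty$ and $-\infty$. The spikes form one cycle, so $G^\pm$ have the same value of $\sigma$ for all $j$. This value $\ell>0$ is called the \emph{translation length}.

\begin{dfn}[Shadows]
In Setting S, the \emph{$X$-shadow} is the interval around $-\beta_0$ in the bottom for $I_0$ that $f$ maps to depth greater than $X$. A number $X\ge\ell+10$ is \emph{admissible} if the $X$-shadow has length at most $20$.
\end{dfn}

Fix an admissible $X$. In Setting P, put $X=0$. Let $\ol W=W+X+1$. In Setting S we have $w_0\le2(w_1+2X)+20$. Thus, in both settings,
\begin{equation}\label{e:comp}
w_j\ge W/3-3X\quad\text{for all } j.
\end{equation}
Points of depth at most $X'$, where $X'\ge X$, can be mapped to depth greater than $X'$ only from the shadow. This gives the following property.

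\begin{itemize}
\item[(V)] Let $J$ be an interval of depth at most $X'\ge X$ (in Setting P, of length at most a period). One can remove at most $2^r$ intervals of length at most $20$ from $J$ so that $g^r$ is continuous on the remaining intervals, and their images have total length at most $2^{r+1}(W+2X')$.
\end{itemize}

\subsection{Breaks}

\begin{lem}\label{l:breaks}
There is an absolute constant $N_1$ such that more than half of the indices $j$ have the following property. For every $t$, the breaks in the core of $I_j^t$ can be covered by $N_1$ unit intervals. Moreover, at most $N_1$ roofs (modulo the period, in Setting P) have length at least $N_1$ for some $t$.
\end{lem}

\begin{proof}
Let $x$ be a break for $t=0$. At the point $x+0.55i$, the bottom has harmonic measure $0.45$, and each roof has at most $0.275$. So, on a disk of definite radius around this point, the bottom has the largest harmonic measure, and this measure is less than $1/2$. Take such disks for a $1$-separated set of breaks in each core. They project injectively to disjoint subsets of $S\sm\bigcup F_j$ (cores shorter than $1$ can be ignored). The latter set has hyperbolic area at most $3\pi N$ by the Gauss--Bonnet formula. This proves the lemma for $t=0$, and so in Setting S.

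A point $x$ is far from the breaks if and only if $u_I(x+i/2)$ is close to $1/2$ for some roof $I$. Therefore, in Setting P, the case of general $t$ follows from \eqref{e:tight}, after enlarging $N_1$.
\end{proof}

\subsection{The Green function in a channel}
Let $h$ be the Green function of $\Kc^T$ with pole at infinity, extended by zero. Normalize it so that the largest mass that $\Delta h$ gives to a cluster equals $1$.

There are an index $j_0$ and, for every $t$, a point $z_t$ of height $1/2$ and depth at most $1$ in the strip for $I^t_{j_0}$, whose projection satisfies
\begin{equation}\label{e:exposed}
h\ge \frac1{C_1q\ol W},
\end{equation}
where $C_1$ is absolute. In Setting P, this holds because the mean of $h$ along the midline around the heaviest cluster is at least $1/(3W)$. In Setting S, some side has mass at least $1/q$. This mass equals $2\int h(\pi_{j_0}(x+i/2))\,dx$. The integrand decays exponentially beyond depth $1$, by the boundary Harnack inequality in a half-strip.

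\begin{dfn}[Exposed points]
A point $x$ of the bottom for $I_i$ is \emph{exposed} if $f^t(x)=\re z_t$ for some $t\le T$ with $i+t\equiv j_0\pmod N$. In Setting P, the equality is understood modulo the period.
\end{dfn}

\begin{prop}\label{p:bury}
There is an index $i$ as in Lemma \ref{l:breaks} such that every exposed point of depth at most $kX$ lies within distance $C_k(\ol W^{1/2}+q)$ of a break.
\end{prop}

\begin{proof}
In each cluster of $\Kc$, mark two points that realize its diameter. Let $P$ consist of their images under $f^T$ and of the points $f^j(0)$, $0\le j\le T+N$. The hyperbolic area of $Y=\C\sm P$ is at most $C_kN$. Funnels are disjoint, so we can choose $i$ as in Lemma \ref{l:breaks} for which $F_i^T$ has $Y$-area at most $C_k$. Put $\tilde Y=f^{-T}(Y)$, and call the points of $f^{-T}(P)$ \emph{punctures}. The map $f^T:\tilde Y\to Y$ is a local isometry.

Let $x$ be exposed at time $t$, and put $H=h\circ f^t$. This subharmonic function vanishes on $\Kc$. Let $D=2^{kq+1}$. Along a pullback of a cluster, passages through the critical point are at least $n$ steps apart. Hence each component of $f^{-t}(\Kc^T)$ has $\Delta H$-mass at most $D$. By \eqref{e:collar}, these components have disjoint collars of modulus at least $1/(CqD\ol W)$. Each of them contains a puncture.

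Suppose that there are no breaks within distance $L=C_k'(\ol W^{1/2}+q)$ of $x$, where $C_k'$ is large. We claim that, on each side of $x$, at distance between $L/2$ and $L-1$, there is a vertical segment of $\Sigma$ on which
\begin{equation}\label{e:cross}
H\circ\pi_i\le CqD^2\ol W.
\end{equation}
The function $H\circ\pi_i$ vanishes on the bottom and on the roof. So \eqref{e:cross} and the maximum principle give $H\circ\pi_i\le CqD^2\ol We^{-L}$ over $[x-1,x+1]$. This contradicts \eqref{e:schw} and \eqref{e:exposed}. It remains to prove the claim.

\emph{Step 1: a short curve.} By (V), the required range contains an interval $J$ with $|J|\ge2^{-k-3}L$ on which $g^k$ is continuous and $|g^kJ|\le C_k(\ol W+L)$. By the length--area inequality in $F_i^T$, some horizontal segment over $g^kJ$ of height less than $1/2$ has $Y$-length at most $C_k(\ol W+L)^{1/2}$. By \eqref{e:schw}, its pullback runs along $J$, up to an error $1$ at the ends. Since $L$ is much larger than $C_k(\ol W+L)^{1/2}$, there is a window $J'\subset J$ of length $100$, all of whose vertical segments are crossed by an arc of $\tilde Y$-length at most $\eta$. Here $\eta$ is as small an absolute constant as we wish. Let $\gamma\subset\C$ be the projection of this arc, let $r$ be its Euclidean diameter, and take $z\in\gamma$.

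\emph{Step 2: a round annulus.} By Lemma \ref{l:emb}, the vertical segments over $J'$ project to a family of width $100>2\pi/\log2$. So, if all of them meet a round disk, then one of them lies in the concentric disk of twice the radius. In particular, one of them lies in the disk $\{|\zeta-z|<2r\}$.

Let $B$ be the cluster containing $K_i$, and put $d=\diam B$. The same remark shows that $\gamma$ comes within distance $2d$ of $B$. The cluster $B$ has two punctures at distance $d$, so the density of the metric of $\tilde Y$ is at least $1/(Cd)$ within distance $3d$ of $B$. Since $\eta$ is small, $d>1000r$. For the same reason, any two punctures within distance $1000r$ of $z$ are at distance less than $r$. Therefore, for $R=2r$ or for $R=30r$, the annulus $\{R\le|\zeta-z|\le10R\}$ contains no punctures. It is crossed by $B$.

\emph{Step 3: the bound.} A component of $f^{-t}(\Kc^T)$ that meets $A=\{2R<|\zeta-z|<5R\}$ contains a puncture, so it crosses one of the two adjacent round annuli of ratio $2$. If $m\ge2$ components cross such an annulus, then every concentric circle in it crosses their $m$ collars. The length--area inequality gives $m\le CqD\ol W$. So $\Delta H(A)\le M_0:=CqD^2\ol W$.

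On $A$, write $H$ as a positive harmonic function minus the Green potential of $\Delta H$. On the circle $|\zeta-z|=s$, this potential is at most a constant times
$$
\int_A\log\frac{10R}{\bigl|s-|\zeta'-z|\bigr|}\,\Delta H(\zeta').
$$
Averaging over $s\in[3R,4R]$, we find a circle on which the potential is at most $CM_0$. This circle meets $B$, where $H=0$. By Harnack's inequality, $H\le CM_0$ on the circle, and so inside it. This proves \eqref{e:cross}.
\end{proof}

From now on, $i$ is the index given by Proposition \ref{p:bury}.

\subsection{Expansion}\label{ss:exp}
Put $s=N_1$ and $\kappa_1=1/(100N_1+100)$.

\begin{lem}\label{l:exp}
There are absolute constants $\eps_1>0$ and $C$, independent of $k$, with the following property. Suppose that $W\ge C(X+1)$. Let $J$ be an interval in the core of $I_i^t$, where $t\le T-sN$, and let $|J|\ge\kappa_1W$. If $g^rJ$ is an interval in the core for every $r\le s$, then $|g^sJ|\ge|J|+\eps_1W$.
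\end{lem}

\begin{proof}
Suppose not. Take an interval $J'\subset J$ of length at least $W/C$ that lies under one roof $I^{(0)}$. This roof is itself a lifted side, and we can consider the derivative of $g^s$ along it. At distance at least $1$ from the breaks, the coordinate $x$ and the roof's own strip coordinate are uniformly bi-Lipschitz equivalent. In the latter, $J'+i$ has bounded depth. By (V), the derivative of $g^s$ at $x+i$ is at most an absolute constant $C_2$ for half of the points $x\in J'$. The set where $(g^s)'(x)>1+\sqrt{\eps_1}$ has length at most $\sqrt{\eps_1}W$. The set where some $g^r(x)$, $r\le s$, is within distance $N_1$ of a break has bounded length. For small $\eps_1$, we can choose a point $x$ of the first set that is outside the last two.

Let $I^{(r)}$ be the roof over $g^r(x)$. We claim that $g^r$ maps the vertical segment at $x$ to an arc that joins the bottom to $I^{(r)}$. The branch of $g^{-r}$ at the roof extends by reflection and has derivative at least $1/C_2$. By the Schwarz lemma, its image of a funnel covers a half-disk around $x+i$ of some radius $\delta=\delta(C_2)$. The branch at the bottom extends to a self-map of $\{|y|<1\}$ with derivative close to $1$ at a real point. If $\eps_1$ is small, it is close to a translation on a large compact set. So its inverse is defined along our segment up to height $1-\delta/2$, and takes the endpoint into the lifted funnel of $I^{(r)}$. The rest of the segment lies in the half-disk, so its image stays in one lifted funnel. This proves the claim.

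By Lemma \ref{l:breaks}, there are $r<r'\le s$ with $I^{(r)}=I^{(r')}=:I$. Thus a branch $G$ of $g^{r-r'}$ maps the bottom into the bottom and $I$ into $I$.

In Setting S, the roof $I$ is bounded, so the double of $\Sigma$ across the bottom and $I$ is an annulus of finite modulus. The map $G$ extends to a homotopically nontrivial holomorphic self-map of this annulus, which must be an automorphism. This is impossible, as $G(\R)\ne\R$.

In Setting P, let $\omega^t=\sup_\Sigma(1-y)u^t_I$. At the two times in question $\omega^t>1/5$, so both factors lie in $[1/5,4/5]$ where the supremum is nearly attained. By \eqref{e:tight}, $\omega^t$ varies with $t$ by at most $C\eps$. On the other hand, $G$ does not decrease $u_I$, and it increases $1-y$ by $\kappa$, see \eqref{e:kappa}. So the two values of $\omega^t$ differ by at least $\kappa/5$. This is a contradiction for small $\eps$.
\end{proof}

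\begin{prop}\label{p:width}
One has $W\le C(X+q)$. In particular, in Setting P, the number $W$ is at most an absolute constant $W_0$.
\end{prop}

\begin{proof}
Fix $k>s(2/\eps_1+2)+N_1+3$. Suppose that $W/(X+q)$ is large. By \eqref{e:comp}, the core of $I_i$ contains an interval of length $20\kappa_1W$ without breaks. By Proposition \ref{p:bury}, its middle half $J^*$ has no exposed points. Hence $g^{k-1}J^*$ does not cover the whole side.

In Setting P, put $J=J^*$. In Setting S, the interval $J^*$ contains at most one discontinuity of $g^{k-1}$. We pass to a half of $J^*$ without discontinuities. At each step of $g$, the points that leave the core form end intervals of total length at most $2X+20$. We remove them and obtain an interval $J$ with $|J|\ge\kappa_1W$.

In both settings, all $g^rJ$ with $r<k$ are intervals in the core, so they are shorter than $2W$. By Lemma \ref{l:exp}, their lengths increase by $\eps_1W$ every $s$ steps. This contradicts the choice of $k$.
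\end{proof}

\section{Satellite renormalization}\label{s:sat}
In this section, we prove Theorem \ref{t:sat}. For $n=1$ it follows from the classical inequality, so let $n\ge2$. Suppose that $q\log|\rho|>A$ somewhere on $M'$, where $A$ is a large absolute constant. The maximum is attained on $\partial M'$, which is connected and contains the root. So we can choose a Misiurewicz parameter $c\in M'$ with
$$
A<\alpha:=q\log|\rho|<2A.
$$
We are now in Setting S. We will bound $\ell$ in terms of $\ol W$, and $X$ in terms of $\ell$.

\subsection{The translation length}

\begin{lem}\label{l:ell}
For every admissible $X$, one has $\ell\le C(\ol W^{1/2}+q)$.
\end{lem}

\begin{proof}
Let $x_0$ be exposed at a time $t<N$. The points $x_r=(G^+)^r(x_0)$, $0\le r\le N_1$, are exposed, and $x_{r+1}\ge x_r+\ell$. By \eqref{e:spike}, their depths are at most $(N_1+1)\ell+C$, which is less than $kX$ if $\ell$ is large. By Lemma \ref{l:breaks}, one of them is at distance at least $\ell/2-1$ from all breaks. Apply Proposition \ref{p:bury}.
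\end{proof}

Let $\beta=\beta_1$, and let $\Psi$ be a linearizing coordinate at $\beta$, so that $\Psi\circ f^n=\rho\Psi$. It extends univalently to any domain on which the branch of $g^{-1}$ fixing $\beta$ is a self-map with iterates converging to $\beta$. Put $u=\log|\Psi|$, and call $|d\Psi/\Psi|$ the \emph{flat} metric. The torus $\C^*/\rho^\Z$ has flat area $2\pi\alpha/q$.

The channels under the unbounded roofs of different spikes are disjoint, by the proof of Lemma \ref{l:emb}. The local branches of $f^{-jn}$, $0\le j<q$, carry one spike at $\beta$ to all $q$ of them and change the depth by at most $\ell+C$. Hence the quotient of a spike by $g$ embeds in the torus. It is an annulus of modulus $1/\ell$, and its essential loops have flat length at least $\alpha$. As in the classical inequality, we get
\begin{equation}\label{e:ply}
\ell\ge q\alpha/2\pi.
\end{equation}
In particular, $\ell$ is large. A piece of a spike of length $\ell/2$ has flat area at most $CA$, and $g$ increases $u$ by $\alpha$. By the Cauchy--Schwarz inequality, there is a number $u_*$ such that, in all spikes at $\beta$,
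\begin{equation}\label{e:level}
|u-u_*+\alpha d/\ell|\le C(A+\sqrt{A\ell})\quad\text{at depth } d\ge2,\ \ \tfrac14\le y\le\tfrac34.
\end{equation}

\subsection{A little Julia set as a strip}
Let $V=(K_1\sm\{\beta\})\cup F_1$. This Jordan domain is bounded by the midline and $\beta$. We use the coordinates $x,y$ on $F_1$. The component of $g^{-1}(V)$ that meets $K_1$ lies in $V$. It covers $V$ with degree two and with critical value $c$.

Fix a large absolute constant $d_0$, and put $a=a_1-d_0$ and $b=b_1+d_0$. Map $V$ onto a half-plane so that $\beta$ goes to infinity. Let $\hat a$, $\hat b$, $\hat c$ be the images of $a+i/2$, $b+i/2$, $c$. The two ends of the side play symmetric roles, so we may assume that $|\hat c-\hat b|\ge|\hat c-\hat a|$. Logarithmic polar coordinates centered at $\hat b$ identify $V$ with a strip $\{(\xi,\eta)\mid 0<\eta<1\}$, where $\beta$ is $\xi=+\infty$. The part $x>b$ of the midline is the line $\eta=0$. On the line $\eta=1$, the coordinate $\xi$ is a decreasing function of $x$. Writing $\xi_c=\xi(c)$, we have
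$$
\eta(c)\ge1/2,\qquad \xi(a+i/2)\le\xi_c+1.
$$
Let $\xi_m=\xi(b+1+m\ell+i/2)$, and normalize so that $\xi_0=0$. Reflection in the midline, the Schwarz lemma and the Koebe theorem show that, for $1/4\le y\le1/2$,
\begin{equation}\label{e:band}
\xi\le C\ \text{ if }|x-b|\le1,\qquad |\nabla_{x,y}\xi|\le C\ \text{ if }|x-b|\ge1.
\end{equation}

Slit $V$ along the vertical segment from $c$ to the line $\eta=1$. Let $G$ be the branch of $g^{-1}$ on the slit domain that equals $G^+$ near $\eta=0$. It is injective and takes values in $V$. Since $d_0$ is large, \eqref{e:spike} and the Koebe theorem show that $G$ maps the line $\eta=0$ to a graph over a part of the $\xi$-axis. Let $\xi+\tau(\xi)$ be the abscissa of $G(\xi,0)$. Then $0<\tau\le C\ell$ for $\xi\ge0$, and $\xi_{m+1}-\xi_m=\tau(\xi_m)+O(1)$.

\begin{lem}\label{l:tau}
One has $\tau\ge qA/10$ everywhere.
\end{lem}

\begin{proof}
Let $\xi<\xi'$, and let $Z$ be the part of the slit strip over $(\xi-2,\xi'+2)$. Double its Euclidean metric over $[\xi_c-1,\xi_c+1]$, and carry the result to $G(Z)$. Take a vertical line with abscissa between $\xi+\tau(\xi)$ and $\xi'+\tau(\xi')$. Follow it upwards from the graph until it leaves $G(Z)$. Its preimage joins $\eta=0$ to the line $\eta=1$, to a lateral side, or to the slit. So its length is at least $1$, because $\eta(c)\ge1/2$. The area is at most $\xi'-\xi+C$. Hence $\tau(\xi')\le\tau(\xi)+C$.

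Near $\beta$, let $\Theta(u)$ be the angular measure of $\Psi(V)$ at level $u$. The $q$ sets $\rho^{-j}\Psi(V)$, $0\le j<q$, are disjoint near $0$. So the mean of $\Theta$ over an interval of length $\alpha$ is at most $2\pi/q$. By the Ahlfors distortion theorem \cite{Ahl73}, $\liminf\xi_m/m\ge q\alpha/2\pi$. Together with the first paragraph, this gives $\tau\ge q\alpha/2\pi-C$.
\end{proof}

Put $\xi^*=\max(\xi_c,\xi_1)+2$. For $\xi\ge\xi^*$, the upper boundary lies in the spike $x<a$, and $G=G^-$ along it. By the length--area inequality, there is a vertical segment with abscissa in $[\xi^*,\xi^*+1]$ whose image has horizontal extent at most $C$. Let $V'$ be the part of $V$ between this segment and $\beta$. By \eqref{e:band} and Lemma \ref{l:tau}, the image of $\partial V'$ lies in $\{\xi\ge\xi^*+qA/20\}$, and hence so does $G(V')$. Thus $\Psi$ extends to $V'$.

The square over $[\xi^*+1,\xi^*+2]$ is disjoint from all its pullbacks along the base cycle, so its flat area is at most $CA$. Choose in it a vertical segment $\gamma$ of flat length at most $C\sqrt A$. Let $d^+$ and $d^-$ be the depths of its lower and upper endpoints. By \eqref{e:level},
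\begin{equation}\label{e:shear}
|d^+-d^-|\le C\ell(1+\sqrt{\ell/A}).
\end{equation}

\begin{lem}\label{l:depth}
Let $W'=W+d^-+\ell$. Then $d^+\le C\ell(1+\sqrt{W'/A})$.
\end{lem}

\begin{proof}
We first show that, if $\xi_1\le\xi<\xi'$ and $\xi'+\tau(\xi')\le\xi_c-C$, then
\begin{equation}\label{e:stack}
\xi'-\xi\le C\sqrt{W'\tau(\xi)}.
\end{equation}
Take $Z$ and the metric on $G(Z)$ as in Lemma \ref{l:tau}. Consider the rectangle
$$
\Rc=\{a_1-d^-\le x\le b,\ \ 1/4\le y<1/2\}
$$
in the funnel. It lines the upper boundary of the strip $V$.

Suppose that $z'\in Z$ and $z=G(z')\in\Rc$. By \eqref{e:schw}, $z'$ has height at least $1/4$. Join $z'$ to the midline, and then along the midline to the line $\eta=0$. This path stays in $\{\xi<\xi_c\}$, so $z=G^+(z')$. Therefore $x(z)\ge x(z')+\ell-1>x(z')$. Since $\xi$ decreases with $x$ on the upper boundary, \eqref{e:band} gives
\begin{equation}\label{e:back}
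\xi(z')\ge\xi(z)-C.
\end{equation}

For $0<\eps\le1$, take the maximum of our metric on $G(Z)$ and of the metric $\eps|dx+i\,dy|$ on $\Rc$. Its area is at most $\xi'-\xi+4+\eps^2W'$. Follow one of the vertical lines of Lemma \ref{l:tau}. If it leaves $G(Z)$ before entering $\Rc$, then it gains length $1$, and later $\eps/4$ more in crossing $\Rc$. If it enters $\Rc$ first, then by \eqref{e:back} its preimage has moved horizontally by at least $qA/10-C\ge2$. So every line has length at least $1+\eps/4$, and
$$
(\xi'-\xi-\tau(\xi))(1+\eps/2)\le\xi'-\xi+4+\eps^2W'.
$$
Since $\tau(\xi)\le CW'$, optimizing in $\eps$ gives \eqref{e:stack}.

Now consider the indices $m\ge1$ with $\xi_{m+2}\le\xi_c$. By \eqref{e:stack}, at most $C\sqrt{W'/t}$ of them satisfy $t\le\tau(\xi_m)<2t$. Summing over dyadic $t\ge qA/20$, we see that there are at most $C\sqrt{W'/A}$ such indices. The segment $\gamma$ is reached within a bounded number of further periods.
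\end{proof}

\subsection{The shadow}

\begin{lem}\label{l:shadow}
If the absolute constant $C_3$ is large enough, then the number $X=d^++C_3\ell(1+\sqrt{\ell/A})$ is admissible.
\end{lem}

\begin{proof}
Let $V_0$ be the part of $V$ between $\gamma$ and $\beta$. Let $V_j$, $0\le j<q$, be its pullback under $f^{jn}$ along the base cycle. Then $V_j\subset K_{1-jn}\cup F_{1-jn}$. It is bounded by a pullback of $\gamma$ and by two curves that closely follow the midlines in the adjacent spikes. In each spike at $\beta$, take the band $1/3<y<2/3$ of depth greater than $d_1=\max d^\pm+3\ell$. By \eqref{e:band} and Lemma \ref{l:tau}, the long edges of the bands lie inside the domains $V_j$. Beyond depth $d_1$, the long edges of the $V_j$ lie inside the bands.

Thus $\beta$, the $V_j$ and the bands form a topological disk $\Nc$, on which $\Psi$ is univalent. By \eqref{e:level}, \eqref{e:shear} and the choice of $\gamma$, we have
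$$
u\ge u_0:=u_*-\alpha d^+/\ell-C(A+\sqrt{A\ell})\quad\text{on }\partial\Nc.
$$
Hence $\Psi(\Nc)$ contains the disk of radius $e^{u_0}$. If $C_3$ is large, both ends of the midline of $F_1$ lie in $\{u<u_0-1\}$ beyond depth $X$.

Pull $\Nc$ back by $f$ to a disk $\Nc'$ around $-\beta_0$. The pullback of $V_j$, $j\ne0$, meets $f^{-1}(\Kc)$ only in $-K_{-jn}$, and so misses $\Kc$. Hence $\Nc'\sm K_0\subset S$. The covering $\pi_0$ has a continuous section over $\Nc'\sm K_0$. Indeed, over the pullback of $V_0\sm K_1$ we use the standard lift of the funnel $F_0$. The pullbacks of the bands and of the other $V_j$ form a simply connected sector. Near $-\beta_0$ this sector lies in $F_0$, and we continue the same lift from there.

The two ends of the midline beyond depth $X$ pull back and lift to arcs that run along the $X$-shadow. By \eqref{e:schw}, these arcs cross the vertical segments over the whole shadow, except for a set of length at most $2$. From the crossing point, such a segment goes on to the top of $\Sigma$. It must therefore leave every compact part of $\Nc'$, and so it crosses the pullback of the annulus $\{u_0-1<u<u_0\}$. These segments form a family of width at most $2\pi$. So the shadow has length at most $2\pi+2$.
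\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sat}]
Take $X$ from Lemma \ref{l:shadow}. By \eqref{e:shear}, $W'\le\ol W$. By Lemma \ref{l:depth},
$$
X\le C\ell\bigl(1+(\ol W/A)^{1/2}\bigr).
$$
By \eqref{e:ply}, $q\le 2\pi\ell/A$. So Proposition \ref{p:width} gives $\ol W\le CX$, and Lemma \ref{l:ell} gives $\ell\le C\ol W^{1/2}$. Altogether,
$$
\ol W\le C\ol W^{1/2}+C\ol W/\sqrt A.
$$
Since $\ol W\ge\ell\ge A/\pi$, this is impossible for large $A$.
\end{proof}

\section{Multipliers}\label{s:mult}
In this section, we prove Theorem \ref{t:mult}. Suppose that there is a sequence of cycles $\Oc=\{z_1,\dots,z_n\}$ with $|\rho|>1$, $|\rho|\to1$ and $d\rho/dc=0$. The multiplier has finitely many critical values for each period, so $n\to\infty$. We may assume that $\rho$ converges. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence, and constants may depend on the limit of $\rho$.

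\subsection{An invariant quadratic differential}
Following \cite{Lev09}, put $\qf=\qf(z)dz^2$, where
$$
\qf(z)=\sum_j\left(\frac1{(z-z_j)^2}+\frac{(f^n)''(z_j)}{\rho(1-\rho)(z-z_j)}\right).
$$
Levin's identity \cite{Lev09} says that $\qf-f_*\qf$ is a constant multiple of $(d\rho/dc)\,dz^2/(z-c)$. So $f_*\qf=\qf$. Comparing expansions at infinity gives $\qf(z)=O(z^{-3})$. Thus $\infty$ is at most a simple pole.

For $s\ge1$, define the \emph{loss} $\Lc_s=(f^{sn})_*|\qf|-|\qf|\ge0$. Removing small disks around the cycle and comparing them with their preimages, as in \cite{Eps99}, we obtain
\begin{equation}\label{e:loss}
\int\Lc_s=2\pi ns\log|\rho|.
\end{equation}

Horizontal trajectories of $\qf$ are radial at the $z_j$. Apart from finitely many, those ending at the cycle fill at most $3n$ disjoint infinite flat strips. Each strip joins two points of $\Oc$, and the widths add up to $\pi n$; see \cite{Str84}. No width exceeds $2\pi$, so at least $n/4$ strips have width at least $1/2$. Hence, for boundedly many values of $s$, we can choose an embedded strip
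$$
\Pi=\{w=x+iy\mid |y|<1/4\}\subset\C,\qquad \qf=dw^2,
$$
that contains $O(1)$ critical values of $f^{sn}$ and satisfies $\int_\Pi\Lc_s=O(\log|\rho|)$. We may also require that $\Pi$ carry at most a fraction $O(1/n)$ of one more given measure.

Let $G$ be the branch of $f^{-sn}$ that fixes the left end of $\Pi$, and put $\phi=G^*\qf/\qf$. The values of this ratio over all branches add up to $1$. Regarding $\Lc_s$ as a density on $\Pi$, we get
\begin{equation}\label{e:tri}
|\phi|+|1-\phi|-1\le\Lc_s.
\end{equation}
Suppose that the principal value $L$ of $\log\rho^s$ satisfies $|L|\le1/100$. Write $G(w)=w+V(w)$. Then $\phi=(1+V')^2$, and $V\to-L$ at the left end.

Fix a small absolute constant $\delta$ and a line $y=y_0$ with $|y_0|\le1/100$. Say that $G$ is \emph{controlled up to $x_0$} if the following holds for $x\le x_0$: the function $\phi$ is holomorphic with $|\phi-1|\le\delta$ for $|y|\le1/5$, and $|V+L|\le|L|/10$ on the line. This is true for very negative $x_0$.

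\begin{lem}\label{l:prop}
If $G$ is controlled up to $x_0$, then $\phi$ is holomorphic on $\{|x-x_0|\le1,\ |y|\le1/5\}$ and has oscillation $o(1)$ there, uniformly in $x_0$.
\end{lem}

\begin{proof}
Translate $x_0$ to $0$, and pass to a subsequence along which the critical values in $\Pi$ converge. Away from their limits, the sum of $|\phi|$ over all branches is subharmonic, is at least $1$, and tends to $1$ in $L^1$. So it tends to $1$ locally uniformly. By \eqref{e:tri}, every limit of branches of $\phi$ takes values in $[0,1]$, and hence is constant. Our branch therefore tends to a constant greater than $2/3$ along every path. At most one branch can have modulus greater than $2/3$ at a point. So $G$ is single-valued outside small disks around the limits of the critical values.

An inverse branch of a polynomial that is single-valued on a Jordan curve extends inside the curve. The extension has no values in $\Oc$, because $\Pi\cap\Oc=\varnothing$. So $\phi$ is holomorphic in the small disks, and the maximum principle applies.
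\end{proof}

\begin{lem}\label{l:contra}
There is no function $e\ge0$ with $\int_\R e=o(|L|)$ such that control up to $x_0$ implies $|\phi(x+iy_0)-1|\le e(x)$ for $x\le x_0$. The same holds for two branches controlled simultaneously.
\end{lem}

\begin{proof}
Suppose that $e$ exists. Control up to $x_0$ gives $|V+L|=o(|L|)$ on the line. By Lemma \ref{l:prop}, it also gives $|\phi-1|=o(1)$ up to $x_0+1$. So the control extends beyond $x_0$, and therefore to the whole strip. Then $G$ fixes the right end of $\Pi$, where it also has multiplier $\rho^{-s}$. At that end $w=-\log(z-z_j)+\mathrm{const}+o(1)$, so $V\to+L$. This contradicts $|V+L|\le|L|/10$.
\end{proof}

We now construct $e$ in two cases.

\subsection{Irrational rotation}
Suppose that the limit of $\rho$ is not a root of unity. Choose $s_1$ and $s_2$ so that $L_1$ and $L_2$ tend to small nonzero imaginary numbers of opposite signs. Let $y_0=0$, and let $e_0(x)$ be the integral of $\Lc_{s_1}+\Lc_{s_2}$ over the part of $\Pi$ above $[x-1,x+1]$. Then $\int e_0=o(1)$.

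Suppose that both branches are controlled up to $x$. Put $p_j=-V_j'$, so that $1-\phi_j=p_j(2-p_j)$. By \eqref{e:tri}, the distance from $p_j$ to the cone $\{|\arg p|\le\pi/8\}$ is at most $C\Lc_{s_j}$. This distance is subharmonic, so it is at most $Ce_0(x)$ on the disk of radius $1/10$ around $x$.

The branches $G_1$ and $G_2$ commute near the left end, and hence at $w=x$. This means that $V_2m_1=V_1m_2$, where $m_1$ is the mean of $p_1$ over $[w,w+V_2]$, and $m_2$ is the mean of $p_2$ over $[w,w+V_1]$. The argument of $V_1/V_2$ is within $\pi/4$ of $\pi$, while both $m_j$ are within distance $Ce_0(x)$ of the cone. So $|m_j|\le Ce_0(x)$. Harnack's inequality for $\re p_j+Ce_0(x)$ now gives $|p_j(x)|\le Ce_0(x)$. Thus $e=Ce_0$ contradicts Lemma \ref{l:contra}.

\subsection{Rational rotation}
Suppose that $\lambda=\rho^s\to1$ for some $s$. Put $F=f^{sn}$, $v(z)=F(z)-z$ and $\theta=|\lambda-1|$. Let $r(z)$ be the distance from $z$ to the set $\{|F'-1|\ge1/10\}$. For a small absolute constant $\eta$, let $\Omega$ be the union of the components of $\{|v|<\eta r\}$ that meet $\Oc$. Two points of $\Omega$ with the same image lie in a disk on which $|F'-1|<1/10$. So $F$ is injective on $\Omega$.

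\begin{lem}\label{l:area}
One has $\int_\Omega r^{-2}=O(n)$.
\end{lem}

\begin{proof}
Let $P$ consist of $0$, $1$ and the critical values of $F$. The hyperbolic area of $\C\sm P$ is $O(n)$. The points $z$ whose component of $\Omega$ has diameter at most $10^5r(z)$ contribute $O(1)$ per component. It suffices to show that the hyperbolic density at any other point $z\in\Omega$ is at least $1/(Cr(z))$.

Otherwise, for $R=10r(z)$ or for $R=1000r(z)$, the annulus $\{R<|\zeta-z|<9R\}$ misses $P$. It is crossed by a path in $\Omega$, on which $|v|\le10\eta R$. The branch of $F^{-1}$ along the image of this path continues to the universal cover of the annulus. By the Koebe theorem, such branches form a normal family after rescaling. As $\eta\to0$, each of their limits is the identity on a continuum, and so everywhere. Hence, for small $\eta$, we have $|v|\le R/100$ on the circle $|\zeta-z|=3R$. Then $|F'-1|<1/10$ for $|\zeta-z|\le R$, contrary to the definition of $r(z)$.
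\end{proof}

Consider the densities $\Mc=\theta^2|F'|/|v|^2$ and $\nu=\min(|\qf|,4\Mc)$. The ratio $F^*\Mc/\Mc$ is the modulus of
$$
\frac{F'(z)F'(z')(z-z')^2}{(F(z)-F(z'))^2}\quad\text{at } z'=F(z).
$$
The logarithm of this expression is bounded for $|z-z'|<r(z)/2$, is symmetric, and vanishes on the diagonal. So the ratio is $1+O(|v|^2/r^2)$ on $\Omega$, that is, $|F^*\Mc-\Mc|\le C\theta^2/r^2$.

Let $\Omega'=\Omega\cap\{|v|<\eta r/2\}$. The symmetric difference of $\Omega'$ and $F(\Omega')$ lies in $\Omega\cap\{|v|\ge\eta r/4\}$, where $\nu\le C\theta^2/r^2$. Near the cycle, $\nu=|\qf|$. By Lemma \ref{l:area}, the computation that gave \eqref{e:loss} now gives
$$
\int_{\Omega'}(\nu-F^*\nu)=2\pi n\log|\lambda|+O(n\theta^2).
$$
On the other hand, $2(|\qf|-|F^*\qf|)_+\le F^*\Lc_s$ by the triangle inequality. Since $F$ is injective on $\Omega'$, formula \eqref{e:loss} yields
$$
\int_{\Omega'}(\nu-F^*\nu)_+\le\pi n\log|\lambda|+O(n\theta^2).
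$$
Comparing the two relations, we obtain
$$
\log|\lambda|=O(\theta^2),\qquad\int_{\Omega'}|\nu-F^*\nu|=O(n\theta^2).
$$

Let $e$ be the density, relative to $|\qf|$, of $\Lc_s+F_*(\mathbf 1_{\Omega'}|\nu-F^*\nu|)$. Choose $\Pi$, and then $y_0$, so that the integral of $e$ along the line $y=y_0$ is $O(\theta^2)=o(|L|)$. Let $w$ be a controlled point of this line, and let $z$ be the point $G(w)$. Apply the Koebe theorem to the embedding of $\Pi$. Since $|V|\le1.2\,\theta$, we get $|v(z)|=O(\theta)r(z)$, and $4\Mc>|\qf|$ at both $z$ and $F(z)$. The same holds along the line all the way to its left end, so $z\in\Omega'$. Thus $e\ge\Lc_s+\bigl||\phi|-1\bigr|$ at $w$. By \eqref{e:tri}, $|\phi-1|\le e$. This contradicts Lemma \ref{l:contra} and completes the proof of Theorem \ref{t:mult}.

\subsection{Satellite copies}

\begin{prop}\label{p:sat}
There is $q_0$ such that the diameters of satellite copies with $q\ge q_0$ tend to zero as their periods tend to infinity.
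\end{prop}

\begin{proof}
Consider the normalized algebraic curve of pairs $(c,\Oc)$ of period $n$. The multiplier is a proper holomorphic function on it. By \cite{DH84,Mil00}, the set $\{|\rho|\le1\}$ is a disjoint union of closed disks, one for each hyperbolic component $H$ of period $n$, and $\rho$ is injective on each. By Theorem \ref{t:mult}, $\rho$ is unbranched over $\{|\rho|<1+\eps_0\}$. So every $H$ gives a holomorphic function $c_H(\rho)$ on this disk. These functions are uniformly bounded, because all multipliers are large when $|c|$ is large. They map the unit disk onto pairwise disjoint sets. Hence every limit of distinct functions $c_H$ is constant.

By Theorem \ref{t:sat}, a satellite copy attached to $H$ with $q\ge q_0$ lies in $c_H(\{|\rho|\le1+\eps_0/2\})$. Its diameter therefore tends to zero as $n\to\infty$. If $n$ is bounded and $q\to\infty$, the conclusion follows from the classical inequality \cite{Hub93}.
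\end{proof}

\section{Primitive renormalization}\label{s:prim}
In this section, $M'$ is a primitive copy of period $n$, and $g=f^n$. We apply Proposition \ref{p:width} on a neighborhood of $M'$. This is the reason for allowing nonconstant chains.

\subsection{Improving the modulus}

\begin{dfn}[Good parameters]
A parameter $c$ is \emph{$(\mu,m)$-good} if $g$ has a quadratic-like restriction $g:U\to V$ with these properties:
\begin{enumerate}
\item $\md(V\sm\ol U)>\mu$, and $g^j(0)\in U$ for $0\le j\le m$;
\item the sets $f^j(\ol U)$, $1\le j\le n$, are pairwise disjoint;
\item if the critical value is moved within $f(U)$ to the point that $f^{n-1}$ sends to $0$, then $f$ becomes Thurston equivalent to the center of $M'$.
\end{enumerate}
\end{dfn}

This is an open condition. The Thurston class in (3) does not change under continuous deformations. Nor does it change when $U$ is replaced by another domain, if both contain the same continuum through $0$ and $g(0)$. By Thurston's rigidity theorem \cite{DH93}, a good parameter whose critical orbit never leaves $U$ belongs to $M'$. By the compactness of quadratic-like maps \cite[Chapter 5]{McM94}, a limit of $(2\mu,m+2)$-good parameters is $(\mu,m)$-good: take a Carath\'eodory limit and shrink $V$ slightly. (The limit exists because $V$ omits $c$.)

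Write $U^j=g^{-j}(V)\subset U$. For $j\le m+1$, this is a Jordan disk. Rescale the plane by the factor $a(c)=(f^{n-1})'(c)\ne0$, so that $g(z)=g(0)+z^2+\dots$. Then $g$ is a univalent function of $z^2$, and $\ol U$ has bounded hyperbolic diameter in $V$. Let $R$ be the conformal radius of $V$ at $g(0)$. The Koebe theorem gives, with constants depending on $\mu$,
\begin{equation}\label{e:koebe}
|g'(z)|\le C|z|\ \text{ and }\ |z|\le C\sqrt R\ \text{ on }U^2,\qquad \diam U^j\ge1/C.
\end{equation}
The last inequality holds because $U^j$ contains $0$ and a fixed point with $|g'|\ge1$.

\begin{prop}\label{p:improve}
There are absolute constants $\mu>0$ and $m_0$ such that every $c\in M'$ is $(2\mu,m)$-good for all $m$, and every $(\mu,m+m_0)$-good parameter is $(2\mu,m)$-good.
\end{prop}

\begin{proof}
Suppose first that we have a sufficiently tight chain with $W\le W_0$. We turn it into a quadratic-like map (cf. \cite[Proposition 4.10]{McM96}). Let $V'$ be the union of $K_0^n$ and the part $y<1/3$ of its funnel. Let $U'$ be the pullback of $V'$ under $g$ that contains $K_0$. By \eqref{e:tight} and \eqref{e:kappa}, the annulus $V'\sm\ol{U'}$ contains the part $1/3-\kappa<y<1/3-\eps$ of $F_0$, where $\kappa=\kappa(W_0)$. Its modulus is therefore greater than $2\mu$, where $\mu:=\kappa/(5W_0)$. The sets $f^j(\ol{U'})$, $1\le j\le n$, lie in the disjoint sets $K_j\cup F_j$. For $c\in M'$, we apply this and Proposition \ref{p:width} to the constant chain.

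Now let $c$ be $(\mu,m+m_0)$-good. For $l+k<m_0$, the successive pullbacks of $\ol{U^l}$ along the critical orbit form a chain with $K_0^T=\ol{U^l}$ and $K_0=\ol{U^{l+k}}$. By (1) and (2), it has $W\le W_1:=1/\mu$. Let $\omega_j$ be the harmonic measure of $\partial V$ in $V\sm\ol{U^j}$. By (2), the chain is $\eps$-tight if $\omega_{l+k}\le\eps$ on $U^l$.

We claim that $\omega_j\le\vartheta$ on $U^2$, where $\vartheta=\vartheta(\mu)<1$. Let $\Lambda=2\pi\md(V\sm\ol{U^j})$. The function $\Lambda(1-\omega_j)$ is the Green potential in $V$ of a probability measure on $\ol{U^j}$. By \eqref{e:koebe}, it is at least $\max(1/C,\frac12\log R-C)$ on $U^2$, whereas $\Lambda\le\log R+C$. This proves the claim.

By the maximum principle, $\omega_j\le\vartheta\,\omega_{j-2}\circ g^2$ on $U^2$. So $\omega_{l+k}\le\vartheta^{l/2}$ on $U^l$ for even $l$. Choose $l$ so that the chain is tight enough for $W_1$, and put $m_0=l+k+2$. Then $W\le W_0$ by Proposition \ref{p:width}. Moreover, $g^j(0)\in K_0$ for $j\le m+1$. The first paragraph completes the proof.
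\end{proof}

The first assertion of Proposition \ref{p:improve} proves Theorem \ref{t:prim}.

\subsection{Primitive copies}

\begin{prop}\label{p:prim}
The diameters of primitive copies tend to zero as their periods tend to infinity.
\end{prop}

\begin{proof}
For $2\le i\le j-2$, consider the polynomial
$$
\zeta_{ij}(c)=a(c)\bigl(f_c^{nj}(0)-f_c^{ni}(0)\bigr).
$$
There is an absolute $\delta>0$ such that a $(\mu,j)$-good parameter with $|\zeta_{ij}|<\delta$ is $(\mu,j+m_0+2)$-good. Indeed, suppose that $g^{j+l}(0)$ is the last point of the orbit in $U$. Then $g^j(0)\notin U^{l+2}$ and $g^i(0)\in U^{l+3}$. The annulus $U^{l+2}\sm\ol{U^{l+3}}$ has modulus at least $2^{-l-2}\mu$. By \eqref{e:koebe}, $|\zeta_{ij}|$ is bounded below in terms of $l$.

Let $\Delta$ be a component of $\{|\zeta_{ij}|<\delta\}$ that meets $M'$. By Proposition \ref{p:improve}, every $(\mu,j)$-good point of $\Delta$ is $(2\mu,j+2)$-good. So the good points form an open and closed subset of $\Delta$, which is all of $\Delta$. Since $V$ omits $c$, the Koebe theorem gives
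\begin{equation}\label{e:bdd}
|f_c^n(0)|\le C|c|\quad\text{on }\Delta.
\end{equation}

All zeros of $\zeta_{ij}$ in $\Delta$ belong to $M'$. Straightening maps them injectively to zeros of $f_c^j(0)-f_c^i(0)$, so there are at most $2^j$ of them. A zero at a Misiurewicz parameter is simple, and a zero at a center of period $p$ has order $\lfloor(ni-1)/p\rfloor+2$; see \cite{DH84,HT15}. Here $p\ge n$. Thus $\zeta_{ij}$ maps the disk $\Delta$ onto $\{|\zeta|<\delta\}$ with degree at most $2^jj$. It follows that each component $\Delta'\subset\Delta$ of $\{|\zeta_{ij}|<\delta/2\}$ has hyperbolic diameter in $\Delta$ bounded in terms of $j$.

For $c\in M'$, the rescaled little Julia set $K$ has bounded diameter, since $\diam K=\diam g(K)\ge(\diam K)^2/C$. By the pigeonhole principle, $|\zeta_{ij}(c)|<\delta/2$ for some $i,j\le C$. Each $\Delta'$ contains a zero of $\zeta_{ij}$, so $M'$ is covered by a bounded number of sets $\Delta'$. As $\partial M'$ is connected, one of those meeting $\partial M'$ has diameter at least $\diam M'/C$. By the Koebe theorem, \eqref{e:bdd} holds on a round disk of radius $\diam M'/C$ centered at a point of $\partial M$.

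Suppose that $n\to\infty$ while $\diam M'$ stays bounded below. In the limit, we get a disk centered on $\partial M$ on which \eqref{e:bdd} holds for infinitely many $n$. This disk is contained in $M$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:small}]
There are finitely many copies of each period. Apply Propositions \ref{p:sat} and \ref{p:prim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mlc}]
By (Y), it suffices to show that a strictly nested sequence of copies $M_1\supset M_2\supset\cdots$ intersects in one point. Insert all intermediate copies. Then the relative period of a satellite copy $M_{j+1}$ is the ratio of the periods of $M_{j+1}$ and $M_j$. If infinitely many $M_j$ are primitive, or satellite of relative period at least $q_0$, then $\diam M_j\to0$ by Theorem \ref{t:small}. Otherwise the ratios of consecutive periods are bounded, and (DL) applies.
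\end{proof}

\end{document}
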